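# The cohomological DT/PT correspondence in all ranks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We lift the motivic DT/PT correspondence on a projective Calabi–Yau threefold to an isomorphism of vanishing cycle cohomologies, and of complexes of monodromic mixed Hodge modules. The cohomological statement holds in every positive rank, allows strictly semistable objects, and does not need $H^1(\mathcal O_X)=0$. We compute the correction factor explicitly for any orientation data. The main tool is a general splitting theorem for the Donaldson–Thomas sheaf along a $\Theta$-stratification.

## 1. Introduction

Let $X$ be a smooth connected complex projective threefold with a trivialisation of $K_X$ and an ample class.

### 1.1 Previous results

The DT/PT correspondence was conjectured in [PT]. It was proved for Euler characteristics by Toda [To1] and for DT invariants by Bridgeland [Br]. Toda [To2] extended the numerical statement to higher rank, with rank and degree coprime.

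The strongest refinement I know for general projective $X$ is due to Chang [Ch]. In rank one, with $H^1(\mathcal O_X)=0$, he proves
$$\sum_n \mathrm{DT}^{\rm mot}_{n,\beta}\,q^n=\Big(\sum_k \mathrm{DT}^{\rm mot}_{k,0}\,q^k\Big)\Big(\sum_n \mathrm{PT}^{\rm mot}_{n,\beta}\,q^n\Big)\tag{1}$$
in a ring of monodromic motives, and a version over the good moduli space of the wall. His identification of the middle factor with the formula of Behrend–Bryan–Szendrői [BBS] depends on a conjecture about orientations.

Categorified wall-crossing is known in local settings, such as quivers with potential [DM, PaT]; see also [Zh] for stable pairs on local surfaces. Globally, the integral isomorphism of [KPS, De] identifies the graded pieces of a Harder–Narasimhan filtration, which gives identities in Grothendieck groups. The DT sheaf is not pure in general, so such identities do not determine individual cohomology groups. The decomposition theorem of [BDIKP] needs a symmetry condition that fails on the DT/PT wall.

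### 1.2 Setting

Fix orientation data on $X$ compatible with direct sums, for example that of Joyce–Upmeier [JU] used in [Ch]. Write $\varphi$ for the resulting DT monodromic mixed Hodge modules. Put $\mathbb L=\mathbb Q(-1)[-2]$, with its usual square root $\mathbb L^{1/2}$, and $\mathbb Q[t]=H^*(B\mathbb G_m)=\bigoplus_{m\ge0}\mathbb L^m$.

Fix $v=(r,c_1,c_2)$ with $r\geq1$ and $c_i\in H^{2i}(X,\mathbb Z)$. Let $\mathcal M_n$ be the stack of $E\in D^b(X)$ such that:

- $(\operatorname{rk}E,c_1(E),c_2(E))=v$ and $\chi(E)=-n$;
- $\mathcal H^0(E)$ is torsion-free and slope semistable;
- $\mathcal H^1(E)$ has finite length, and the other cohomology sheaves vanish.

It has two open substacks:
$$\mathcal I_n=\{\mathcal H^1(E)=0\},\qquad \mathcal P_n=\{\operatorname{Hom}(\mathcal O_x[-1],E)=0\text{ for all }x\in X\}.$$
These parametrise the DT and PT objects of [To2], without the coprimality assumption.

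The **stable case** means that "semistable" is replaced by "stable". This changes nothing if rank and degree are coprime. In the stable case $\mathcal I_n$ and $\mathcal P_n$ are $\mathbb G_m$-gerbes over algebraic spaces $I_n$ and $P_n$, and $\mathbb L^{-1/2}\varphi$ descends to their DT modules $\varphi_{I_n}$ and $\varphi_{P_n}$.

Let $\mathcal C_k$ be the stack of objects $Q[-1]$ with $Q$ a sheaf of length $k$. Let $p:\mathcal C_k\to S^kX$ be the support map and $\Delta_k:X\to S^kX$ the diagonal. Since $\mathcal C_1=X\times B\mathbb G_m$ is smooth,
$$\varphi_{\mathcal C_1}=\ell\otimes\mathbb L^{-1}$$
for a rank one local system $\ell$ on $X$ with monodromy in $\{\pm1\}$. It is trivial if $H^1(X,\mathbb Z/2)=0$. Define bounded complexes $\mathsf F^r_m$ on $S^mX$ by
$$\bigoplus_{m\ge0}\mathbb L^{rm/2}\,\mathsf F^r_m\,q^m=\operatorname{Sym}\Big(\bigoplus_{k\ge1}\ \bigoplus_{j=-1}^{rk-2}\Delta_{k*}\ell^{\otimes k}\otimes\mathbb L^{j}\,q^k\Big).\tag{2}$$
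Here Sym is taken for convolution along addition of cycles.

A **base** is a family of maps $b:\mathcal M_n\to B_n$ to separated algebraic spaces of finite type, with an action $B_n\times S^kX\to B_{n+k}$ of $\coprod_k S^kX$ compatible with direct sums. Write $\star$ for convolution along the action. One can always take $B_n$ to be a point. In rank one with $H^1(\mathcal O_X)=0$ and $c_1=0$, one can take the good moduli spaces of [Ch].

### 1.3 New results

**Theorem A.** *Fix any $v$ with $r\ge1$, any $n$ and any base.*

*(i) The complexes $b_*\varphi_{\mathcal I_n}$ and $\bigoplus_{k\ge0}b_*\varphi_{\mathcal P_{n-k}}\star\mathsf F^r_k$ have isomorphic perverse truncations $\tau_{\le m}$ for every $m$. In particular, as graded monodromic mixed Hodge structures,*
$$H^*(\mathcal I_n,\varphi)\cong\bigoplus_{k\ge0}H^*(\mathcal P_{n-k},\varphi)\otimes H^*(S^kX,\mathsf F^r_k).$$

*(ii) In the stable case there is an isomorphism of bounded complexes of monodromic mixed Hodge modules on $B_n$:*
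$$b_*\varphi_{I_n}\cong\bigoplus_{k\ge0}b_*\varphi_{P_{n-k}}\star\mathsf F^r_k.$$

**Corollary B.** *Suppose $H^1(\mathcal O_X)=0$. The Hilbert schemes of curves and the moduli spaces of stable pairs satisfy*
$$H^*(I_n(X,\beta),\varphi)\cong\bigoplus_{k\ge0}H^*(P_{n-k}(X,\beta),\varphi)\otimes H^*(\operatorname{Hilb}^kX,\varphi).$$
*Moreover,*
$$\bigoplus_m\mathbb L^{m/2}H^*(\operatorname{Hilb}^mX,\varphi)\,q^m\cong\operatorname{Sym}\Big(\bigoplus_{k\ge1}\mathbb L^{-1}H^*(X,\ell^{\otimes k})\otimes H^*(\mathbb P^{k-1})\,q^k\Big).$$

Thus (1) holds for actual Poincaré polynomials, and each $H^i(P_n(X,\beta),\varphi)$ is a direct summand of $H^i(I_n(X,\beta),\varphi)$. If $\ell$ is trivial, for instance if $X$ is simply connected, the second formula gives the Hodge realisation of the formula of [BBS] without the orientation conjecture of [Ch].

The main tool applies to general stacks. Admissibility is a mild condition defined in §3.

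**Theorem C.** *Let $\mathcal X$ be an oriented $(-1)$-shifted symplectic stack of finite type with affine diagonal. Let $\mathcal X_0\subset\dots\subset\mathcal X_N=\mathcal X$ be open substacks such that each $\mathcal X_k\setminus\mathcal X_{k-1}$ is an admissible $\Theta$-stratum in $\mathcal X_k$, with centre $\mathcal Z_k$ and virtual dimension $e_k$. For every map $b$ from $\mathcal X$ to a separated algebraic space of finite type,*
$$b_*\varphi_{\mathcal X}\cong b_*\varphi_{\mathcal X_0}\oplus\bigoplus_{k=1}^N b_*\big(\mathbb L^{-e_k/2}\varphi_{\mathcal Z_k}\big).$$

No purity, symmetry or good moduli space is assumed.

Finally, the same geometry and Bu's integral identity extend (1) itself to all ranks.

**Theorem D.** *Suppose $H^1(\mathcal O_X)=0$ and consider the stable case. Put $\mathrm{DT}^{\rm mot}_{n,v}=(\mathbb L^{1/2}-\mathbb L^{-1/2})\int_{\mathcal I_n}\nu^{\rm mot}$, and define $\mathrm{PT}^{\rm mot}_{n,v}$ likewise. Let $Z_0(q)$ be the middle factor of (1). In the ring of monodromic motives of [Bu, Ch],*
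$$\sum_n\mathrm{DT}^{\rm mot}_{n,v}\,q^n=\prod_{j=1}^rZ_0\big(\mathbb L^{j-\frac{r+1}2}q\big)\cdot\sum_n\mathrm{PT}^{\rm mot}_{n,v}\,q^n.$$

The isomorphisms in Theorem A come from Krull–Schmidt cancellation and are not claimed to be canonical.

## 2. Results used

We use the six operations for monodromic mixed Hodge modules on stacks [BDIKP, §5]. Let $\mathsf D^+$ denote bounded below complexes with constructible cohomology, and $\mathsf D^b$ the bounded ones. The functor to underlying complexes of sheaves is conservative and t-exact for the perverse t-structure. So invertibility of a given morphism, and boundedness of an object, can be checked on underlying complexes.

For a stack $\mathcal X$, put $\Theta=[\mathbb A^1/\mathbb G_m]$, $\operatorname{Grad}\mathcal X=\operatorname{Map}(B\mathbb G_m,\mathcal X)$ and $\operatorname{Filt}\mathcal X=\operatorname{Map}(\Theta,\mathcal X)$. There are maps $\mathrm{gr}:\operatorname{Filt}\mathcal X\to\operatorname{Grad}\mathcal X$ and $\mathrm{ev}:\operatorname{Filt}\mathcal X\to\mathcal X$ [HL].

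**(F1) The DT module** ([BBBJ]; [BDIKP, §6]). The module $\varphi$ is perverse, self-dual, and compatible with open restriction and products. On a critical chart it is the vanishing cycle module, twisted by a $\mu_2$-torsor determined by the orientation.

**(F2) The integral isomorphism** ([KPS, Theorem B]; see [BDIKP, De] for Hodge modules). Let $\mathcal X$ be oriented $(-1)$-shifted symplectic and quasi-separated with affine stabilisers. Then $\operatorname{Grad}\mathcal X$ inherits an oriented $(-1)$-shifted symplectic structure, and
$$\mathrm{gr}_*\mathrm{ev}^!\varphi_{\mathcal X}\cong\mathbb L^{-e/2}\varphi_{\operatorname{Grad}\mathcal X},\qquad e=\operatorname{vdim}\operatorname{Filt}\mathcal X.$$

**(F3) Complexes on $X$** ([KPS, §8]; [JU, Theorem 3.6]). For the stack $\mathfrak M$ of complexes on $X$, Grad and Filt parametrise graded and filtered complexes. A filtration lies in a given open substack if and only if its associated graded does.

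On the part $\mathfrak M\times\mathfrak M$ of $\operatorname{Grad}\mathfrak M$ with two prescribed weights, the symplectic form is the product form. Compatibility of the orientation with direct sums means that the induced orientation there is isomorphic to the product orientation. We need no associativity or commutativity for this isomorphism. At a filtration $E_1\to E\to E_2$ one has $e=-\chi(E_2,E_1)=\chi(E_1,E_2)$.

**(F4) Integrality for $\mathcal C_k$** ([BDIKP]). The stack $\mathcal C_k$ is a quotient stack with affine diagonal and good moduli space $S^kX$. At a closed point with stabiliser $G$, its tangent space is the orthogonal representation $\mathfrak g^3$. So the cohomological integrality theorem applies and gives the following.

The complex $p_*\varphi_{\mathcal C_k}$ lies in perverse degrees $\ge1$. Put $\mathsf B_k=\tau_{\le1}p_*\varphi_{\mathcal C_k}$. The BPS module $\mathbb L^{-1/2}\mathsf B_k$ is étale locally zero or the vanishing cycle module of a normalised intersection complex. Hence it is étale locally self-dual. Moreover,
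$$p_*\varphi_{\mathcal C_k}\cong\bigoplus_{\alpha=(k_1,\dots,k_l)\vdash k}\Big(\sigma_{\alpha*}(\mathsf B_{k_1}\boxtimes\dots\boxtimes\mathsf B_{k_l})\otimes\mathbb Q[t_1,\dots,t_l]\Big)^{\mathfrak S_\alpha}.\tag{3}$$
Here $\sigma_\alpha$ adds cycles and $\mathfrak S_\alpha$ permutes equal parts. This group permutes the $t_i$ and acts through some equivariant structure on the box product, which we determine in §5.

**(F5) Affine space** ([DM, Theorem A]; [Da2, Theorem 5.1]). The stack $\mathcal C_k(\mathbb C^3)$ is the critical locus of $W=\operatorname{tr}A[B,C]$ on $[\mathfrak{gl}_k^3/GL_k]$, and
$$\bigoplus_kp_*\varphi_W\,q^k\cong\operatorname{Sym}\Big(\bigoplus_{k\ge1}\Delta_{k*}\mathbb Q_{\mathbb C^3}[2]\otimes\mathbb Q[t]\,q^k\Big).$$
Let $\pi$ forget $C$. By dimensional reduction [Da1, Theorem A.1], $\pi_!\varphi_W$ is the constant sheaf on the stack of commuting pairs $(A,B)$.

## 3. Splitting a Θ-stratum

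Let $\mathcal X$ be of finite type with affine diagonal. A **$\Theta$-stratum** [HL] is given by an open and closed substack $\mathcal Z\subset\operatorname{Grad}\mathcal X$, its centre, such that ev restricts to a closed immersion
$$i:\mathcal S=\mathrm{gr}^{-1}(\mathcal Z)\to\mathcal X.$$
Write $g:\mathcal S\to\mathcal Z$ for gr, $s:\mathcal Z\to\mathcal S$ for the split filtration, and $j$ for the inclusion of the open complement of $\mathcal S$.

The stack $\mathcal Z$ has a tautological central cocharacter of its inertia. Call the stratum **admissible** if this cocharacter is injective and some line bundle $\Lambda$ on $\mathcal Z$ has nonzero weight on every component. Rigidifying then gives a $\mathbb G_m$-gerbe $\rho:\mathcal Z\to\bar{\mathcal Z}$.

We adapt the argument of Atiyah and Bott [AB]. There is no normal bundle here, so we replace their Euler class by a boundedness statement. The first lemma is the standard contraction principle, as in [DG].

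**Lemma 3.1.** *For $K\in\mathsf D^+(\mathcal S)$, the map $g_*K\to g_*s_*s^*K=s^*K$ is an isomorphism.*

*Proof.* Work with underlying complexes. Multiplication on $\Theta$ gives a map $a:\mathbb A^1\times\mathcal S\to\mathcal S$ over $\mathcal Z$ with $a_1=\mathrm{id}$ and $a_0=sg$. This homotopy is constant along $s$, and $a$ factors through $\Theta\times\mathcal S$.

So $a^*K$ is equivariant for scaling of $\mathbb A^1$, and restriction to $0$ gives $\mathrm{pr}_*a^*K\cong g^*s^*K$. Restriction to $1$ then gives a map $g^*s^*K\to K$ which becomes invertible after applying $s^*$.

It therefore suffices to treat the cases $K=g^*N$ and $s^*K=0$. The first is homotopy invariance. In the second, the identity of $g_*K$ factors through $g_*\mathrm{pr}_*a^*K=0$. ∎

**Lemma 3.2.** *Let $\rho:\mathcal Z\to\bar{\mathcal Z}$ be a $\mathbb G_m$-gerbe of finite type stacks, with a line bundle $\Lambda$ of nonzero weight. Let $A\in\mathsf D^b(\mathcal Z)$ lie in a single perverse degree.*

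*(a) There is an $A_0$ with $\rho^*A_0\cong A$ such that the powers of $u=c_1(\Lambda)$ give an isomorphism $\bigoplus_{m\ge0}\mathbb L^mA_0\cong\rho_*A$.*

*(b) If $C\in\mathsf D^b(\mathcal Z)$ and $\rho_*C$ is bounded, then $\rho_*\delta=0$ for every morphism $\delta:C\to A$.*

*Proof.* (a) Let $A_0$ be the lowest perverse truncation of $\rho_*A$. This defines both maps. We may check that they are invertible on underlying complexes, smooth locally on $\bar{\mathcal Z}$.

So assume $\mathcal Z=Y\times B\mathbb G_m$, with $u$ a nonzero multiple of $t$. Since $\mathbb G_m$ is connected, $A=\rho^*A'$ for a shifted perverse sheaf $A'$ on $Y$. Then $\rho_*A=A'\otimes\mathbb Q[t]$, as required.

(b) Put $T=\rho_*C$, $N=\rho_*A$ and $f=\rho_*\delta$. The map $f$ commutes with $u$. By (a), $u^m:\mathbb L^mN\to N$ has a left inverse $\kappa_m$. Hence
$$\mathbb L^m\otimes f=\kappa_m\circ u^m\circ(\mathbb L^m\otimes f)=\kappa_m\circ f\circ u^m.$$
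For large $m$, the object $\mathbb L^mN$ lies in degrees strictly above those of $T$. Then $\kappa_mf:T\to\mathbb L^mN$ is zero, so $f=0$. ∎

**Lemma 3.3.** *For an admissible stratum and $K\in\mathsf D^b(\mathcal X)$, put $C=s^*i^*j_*j^*K$. Then $\rho_*C$ is bounded.*

*Proof.* Work with underlying complexes. A point $z\in\mathcal Z(\mathbb C)$ is a point $x\in\mathcal X(\mathbb C)$ with an embedding $\mathbb G_m\subset\operatorname{Aut}(x)$. By the slice theorem [AHR], applied to this subgroup, there is a smooth representable map $h:[V/\mathbb G_m]\to\mathcal X$, with $V$ a scheme of finite type, and a fixed point of $V$ inducing $z$.

Put $F=V^{\mathbb G_m}$. The induced map $F\to\operatorname{Grad}\mathcal X$ is smooth, since Grad preserves smooth representable maps [HL, §1.1]. Remove from $V$ the connected components of $F$ that do not map to $\mathcal Z$. Then $F\to\bar{\mathcal Z}$ is smooth, and $\rho$ pulls back to $\mathrm{pr}:F\times B\mathbb G_m\to F$. Finitely many such $F$ cover $\bar{\mathcal Z}$. By smooth base change it suffices to bound $\mathrm{pr}_*C'$, where $C'$ is the pullback of $C$ to $F\times B\mathbb G_m$.

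Let $V^\circ\subset V$ be the preimage of $\mathcal X\setminus\mathcal S$. It has no fixed points, because $F$ maps into $\mathcal S$. So $[V^\circ/\mathbb G_m]$ is a Deligne–Mumford stack of finite type, and $t^N=0$ in its rational cohomology for some $N$.

By smooth base change, $h^*j_*j^*K$ is a direct image from $[V^\circ/\mathbb G_m]$. Hence $t^N$ acts by zero on it, on its restriction $C'$, and on $\mathrm{pr}_*C'$.

On the other hand, the Gysin triangle
$$\mathrm{pr}_*C'[-2]\xrightarrow{\ t\ }\mathrm{pr}_*C'\longrightarrow C'|_F$$
has bounded third term. Thus $t$ is an isomorphism between the cohomology sheaves of $\mathrm{pr}_*C'$ in large degrees. Since $t$ is nilpotent, these sheaves vanish. ∎

**Proposition 3.4.** *Let the stratum be admissible, and let $b:\mathcal X\to B$ be as in Theorem C. Suppose $K\in\mathsf D^b(\mathcal X)$ and $g_*i^!K$ lies in a single perverse degree on each component of $\mathcal Z$. Then*
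$$b_*K\cong(bis)_*g_*i^!K\oplus(bj)_*j^*K.$$

*Proof.* Put $A=s^*i^!K$. By Lemma 3.1, $A\cong g_*i^!K$. Apply $s^*i^*$ to the triangle
$$i_*i^!K\to K\to j_*j^*K.\tag{4}$$
This gives a triangle $A\to s^*i^*K\to C\xrightarrow{\delta}A[1]$. By Lemmas 3.2(b) and 3.3, $\rho_*\delta=0$. So $\rho_*A\to\rho_*s^*i^*K$ has a left inverse.

Since $B$ is an algebraic space, $bis$ factors through $\rho$. Also $bi=bisg$, because any map $\Theta\times Y\to B$ factors through $Y$. Consider the commutative square
$$\begin{array}{ccc}b_*i_*i^!K&\longrightarrow&b_*K\\ \downarrow&&\downarrow\\ (bis)_*A&\longrightarrow&(bis)_*s^*i^*K.\end{array}$$
The left arrow is invertible by Lemma 3.1, and the bottom arrow has a left inverse. So the top arrow has a left inverse, and the direct image of (4) splits. ∎

**Proof of Theorem C.** By (F2), Proposition 3.4 applies to $K=\varphi_{\mathcal X_k}$, with $g_*i^!K\cong\mathbb L^{-e_k/2}\varphi_{\mathcal Z_k}$. Induct on $k$. ∎

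## 4. Two stratifications of the wall

The two filtrations below are those behind the Hall algebra identities of [Br, To2]. We show that they give admissible $\Theta$-stratifications. Everything in this section also holds in the stable case.

**Lemma 4.1.** *The stack $\mathcal M_n$ is open in $\mathfrak M$, is of finite type, and has affine diagonal. It is empty for $n\ll0$.*

*Proof.* For $E,E'\in\mathcal M_n$ we have $\operatorname{Ext}^{<0}(E,E')=0$, since $\operatorname{Hom}(\mathcal H^1E,\mathcal H^0E')=0$. So these objects lie in Lieblich's algebraic stack [Li], and their Hom and Isom functors in families are affine.

The defining conditions are constructible, by generic flatness and openness of (semi)stability. To check stability under generisation, let $E$ be a family over a discrete valuation ring with uniformiser $\varpi$, whose special fibre $E_0$ lies in $\mathcal M_n$. There are exact sequences
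$$0\to\mathcal H^i(E)/\varpi\to\mathcal H^i(E_0)\to\ker\big(\varpi\mid\mathcal H^{i+1}(E)\big)\to0.$$
They show that $\mathcal H^i(E)=0$ for $i\ne0,1$, that $\mathcal H^1(E)$ has support finite over the ring, and that $\mathcal H^0(E)$ is flat. The special fibre of $\mathcal H^0(E)$ is a subsheaf of finite colength in $\mathcal H^0(E_0)$, so it is torsion-free and slope (semi)stable. The same then holds for its generic fibre. This proves openness.

For $E\in\mathcal M_n$, the sheaf $\mathcal H^0(E)$ has invariants $v$, and
$$\chi(\mathcal H^0E)=-n+\operatorname{length}\mathcal H^1E\ge-n.$$
Slope semistable torsion-free sheaves with invariants $v$ and $\chi$ bounded below form a bounded family [La, Theorem 4.4]. In particular, $\chi(\mathcal H^0E)$ is bounded above in terms of $v$. So $\mathcal M_n$ is empty for $n\ll0$. For fixed $n$, the sheaves $\mathcal H^0E$ and $\mathcal H^1E$, and hence $E$, range over bounded families. ∎

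Let $E^\vee=R\mathcal Hom(E,\mathcal O_X)$. A torsion-free sheaf $F$ has $\mathcal Ext^3(F,\mathcal O)=0$, and $\mathcal Ext^2(F,\mathcal O)$ has finite length. If $Q$ has length $k$, then $(Q[-1])^\vee$ is a sheaf of length $k$ in degree $2$. Hence for $E\in\mathcal M_n$, the complex $E^\vee$ lies in degrees $\le2$ and we may define
$$d(E)=\operatorname{length}\mathcal H^1(E),\qquad d'(E)=\operatorname{length}\mathcal H^2(E^\vee).$$
Top cohomology sheaves commute with base change, so $d$ and $d'$ are upper semicontinuous. Both are additive on direct sums and equal $k$ on $\mathcal C_k$. We have $\mathcal I_n=\{d=0\}$. We also have $\mathcal P_n=\{d'=0\}$, because
$$\operatorname{Hom}(\mathcal O_x[-1],E)=\operatorname{Hom}(\mathcal H^2(E^\vee),\mathcal O_x).$$

**Lemma 4.2.** *Let $k\ge1$.*

*(a) The locus $\{d=k\}$ is an admissible $\Theta$-stratum in $\{d\le k\}$, with centre $\mathcal I_{n-k}\times\mathcal C_k$ and $e=-rk$.*

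*(b) The locus $\{d'=k\}$ is an admissible $\Theta$-stratum in $\{d'\le k\}$, with centre $\mathcal P_{n-k}\times\mathcal C_k$ and $e=rk$.*

*Proof.* A rank zero summand of an object of $\mathcal M_n$ has $\mathcal H^0=0$. So it has the form $Q[-1]$, and it vanishes if its Euler characteristic does.

Consider graded objects $E'\oplus Q[-1]$ with $E'$ in weight $0$ and $Q$ of length $k$ in weight $\epsilon\in\{\pm1\}$. By the previous paragraph, they form an open and closed substack of $\operatorname{Grad}\mathcal M_n$. By additivity, its intersection with $\operatorname{Grad}\{d\le k\}$ is $\mathcal I_{n-k}\times\mathcal C_k$. Its intersection with $\operatorname{Grad}\{d'\le k\}$ is $\mathcal P_{n-k}\times\mathcal C_k$. The cocharacter is injective, and $\det H^0(Q)$ has weight $\pm k$.

Choose $\epsilon$ so that $\mathcal S$ parametrises triangles $E'\to E\to Q[-1]$ in (a), and triangles $Q[-1]\to E\to E'$ in (b). The values of $e$ follow from (F3) and $\chi(E',Q[-1])=-rk$. It remains to show that ev is a closed immersion with the stated image.

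(a) Let $E$ be a family in $\{d\le k\}$ over a scheme $Y$. In any lift to $\mathcal S$, the complex $E'$ lies in degrees $\le0$. So the triangle is the truncation triangle and $Q=\mathcal H^1(E)$. Thus a lift is unique, and it exists exactly when $\mathcal H^1(E)$ is flat of length $k$ over $Y$.

The direct image of $\mathcal H^1(E)$ on $Y$ commutes with base change and has fibres of dimension $\le k$. It is locally free of rank $k$ exactly when its $(k-1)$-st Fitting ideal vanishes. So ev is the closed immersion defined by that ideal.

(b) Let $d'(E)=k$. Dualising the truncation triangle of $E^\vee$ gives $Q[-1]\to E\to E'$, with $Q$ of length $k$ and $E'^\vee=\tau_{\le1}E^\vee$. Therefore $\operatorname{Hom}(\mathcal O_x[-m],E')=0$ for all $x$ and all $m\le1$.

By the long exact sequence, $E'$ lies in degrees $0,1$, the sheaf $\mathcal H^1(E')$ has finite length, and $\mathcal H^0(E')$ agrees with $\mathcal H^0(E)$ off a finite set. The vanishing for $m=0$ shows that $\mathcal H^0(E')$ is torsion-free, and hence slope (semi)stable. The vanishing for $m=1$ then gives $E'\in\mathcal P_{n-k}$.

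The argument of (a), applied to $E^\vee$ and $\mathcal H^2(E^\vee)$, now finishes the proof. ∎

Put $\mathsf H_k=p_*\varphi_{\mathcal C_k}$. Theorem C, Lemma 4.2, (F1), (F3) and the Künneth formula give
$$\bigoplus_{k\ge0}\mathbb L^{rk/2}\,b_*\varphi_{\mathcal I_{n-k}}\star\mathsf H_k\ \cong\ b_*\varphi_{\mathcal M_n}\ \cong\ \bigoplus_{k\ge0}\mathbb L^{-rk/2}\,b_*\varphi_{\mathcal P_{n-k}}\star\mathsf H_k.\tag{5}$$

## 5. Zero-dimensional sheaves

**Proposition 5.1.** *There is an isomorphism*
$$\bigoplus_k\mathsf H_k\,q^k\cong\operatorname{Sym}\Big(\bigoplus_{k\ge1}\bigoplus_{j\ge-1}\Delta_{k*}\ell^{\otimes k}\otimes\mathbb L^j\,q^k\Big).$$

We first compare $X$ with $\mathbb C^3$ by Moser's method. The comparison is needed only for underlying perverse sheaves.

**Lemma 5.2.** *Let $y=\sum_{i=1}^lk_ix_i\in S^kX$ with the $x_i$ distinct, and put $G=\prod GL_{k_i}$. Over an analytic neighbourhood of $y$, the pair $(\mathcal C_k,\varphi)$ is isomorphic to $(\prod_i\mathcal C_{k_i}(\mathbb C^3),\varphi_W)$ over a neighbourhood of the origin. Here $W=\sum_iW_i$ and $W_i=\operatorname{tr}A_i[B_i,C_i]$. In local coordinates on $X$, the isomorphism is induced by a $G$-equivariant biholomorphism.*

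*Proof.* Local coordinates at the $x_i$ identify $\mathcal C_k$ near $y$ with $[Y/G]$. Here $Y$ is cut out of a saturated neighbourhood of $0\in\mathfrak g^3$ by the Jacobian ideal $J$ of $W$. This ideal is generated by quadrics, namely the entries of the commutators. Let $\mathfrak m$ be the maximal ideal at $0$.

The d-critical structure is an invariant section of $\mathcal O/J^2$. Represent its germ by a function $f$ with $f(0)=0$. By averaging, we may take $f$ invariant under a maximal compact subgroup $G_c$. Since $T_0Y=\mathfrak g^3$, the Jacobian ideal of $f$ is $J$ [Jo, Proposition 2.7].

As $J$ is homogeneous, Euler's formula shows that each homogeneous part of $f$ lies in $\mathfrak mJ$. The invariant cubics in $J$ are spanned by the functions $\operatorname{tr}U[U',U'']$ with $U,U',U''\in\{A_i,B_i,C_i\}$ for some $i$. So the cubic part of $f$ is $\sum c_iW_i$. Its partial derivatives span the quadrics in $J$, so $c_i\neq0$ whenever $k_i>1$. After rescaling,
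$$f=W+h,\qquad h\in\mathfrak m^2J,\qquad\partial h\in J\cap\mathfrak m^3=\mathfrak mJ.$$

Put $f_\tau=W+\tau h$ for $0\le\tau\le1$. Then $\partial f_\tau=(1+\tau M)\,\partial W$ for a matrix $M$ with entries in $\mathfrak m$. Inverting $1+\tau M$ gives a smooth family of holomorphic vector fields $\xi_\tau$, vanishing to second order at $0$, with $\xi_\tau f_\tau=-h$. Average them over $G_c$. Their flow gives a $G_c$-equivariant germ of biholomorphism $\psi$ with $f\circ\psi=W$.

An equivariant holomorphic map on a $G_c$-invariant ball $D$ about $0$ extends uniquely to a $G$-equivariant map on the saturated open set $G\cdot D$ [Sj, §1]. Apply this to $\psi$ and its inverse. By invariance, the extension identifies the two d-critical structures on saturated neighbourhoods.

Finally, $Y\cap G\cdot D$ is star-shaped, so the orientation torsor on it is trivial. Since $G$ is connected, the resulting isomorphism of perverse sheaves descends to the stacks. ∎

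The isomorphism preserves stabilisers. Hence it preserves the strata $S_\alpha\subset S^kX$ of cycles with multiplicities $\alpha$.

**Proof of Proposition 5.1.**

*Step 1: the modules $\mathsf B_k$.* Near a cycle with $l$ distinct points, Lemma 5.2 and (F5) show that $\mathsf H_k$ lies in perverse degrees $\ge l$. So $\mathsf B_k$ is supported on the diagonal. The case $l=1$ shows that its underlying complex is $\Delta_{k*}\ell_k[2]$ for a rank one local system $\ell_k$.

A rank one monodromic variation over $\mathbb Q$ is pure, and its monodromy operator is $\pm1$. Up to a half-integral Tate twist, it is therefore a polarisable rank one variation of type $(0,0)$, that is, a $\{\pm1\}$-local system. The local self-duality in (F4) forces $\mathbb L^{-1/2}\mathsf B_k$ to have weight zero. Hence
$$\mathsf B_k\cong\Delta_{k*}\ell_k\otimes\mathbb L^{-1},\qquad \ell_k^{\otimes2}\cong\mathbb Q,\qquad\ell_1=\ell.$$

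*Step 2: the equivariant structures.* The box product in (3) is a shifted rank one local system on the connected variety $X^l$. So its equivariant structure is the permutation structure twisted by a character $\epsilon_\alpha$ of $\mathfrak S_\alpha$.

The $\alpha$-summand of (3) is a sum of shifted intersection complexes with support $\overline{S_\alpha}$, and these supports are distinct for distinct $\alpha$. In perverse degree $l$, it comes from a rank one local system on $S_\alpha$.

Let $D\subset X$ be a small ball. On $S_\alpha\cap S^kD$, the monodromy of this local system is $\epsilon_\alpha$ composed with the surjection $\pi_1(S_\alpha\cap S^kD)\to\mathfrak S_\alpha$. In (F5) the corresponding local system is trivial. So $\epsilon_\alpha=1$ by Lemma 5.2. This proves the proposition with $\ell_k$ in place of $\ell^{\otimes k}$.

*Step 3: a map $\ell^{\otimes k}\to\ell_k$.* Work with underlying sheaves and let $k\ge2$. Let $\mathcal U\subset\mathcal C_k$ be the open substack of objects $\mathcal O_Z[-1]$ with $Z$ curvilinear. It is smooth and irreducible of dimension $2k$, so $\varphi|_{\mathcal U}[-2k]$ is a rank one local system.

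Let $\ell^{(k)}$ be the descent of $\ell^{\boxtimes k}$ to a local system on $S^kX$. By Step 2, $\varphi[-2k]\cong p^*\ell^{(k)}$ over the locus of distinct points. This locus is dense and Zariski open in $\mathcal U$, so the isomorphism extends to $\mathcal U$.

Put $\mathcal N=p^{-1}(\Delta_kX)_{\rm red}$ and $\mathcal N^\circ=\mathcal N\cap\mathcal U$. The map $p^\circ:\mathcal N^\circ\to X$ is smooth, with connected fibres of dimension $2(k-1)-k=k-2$. So the top cohomology sheaf of $p^\circ_!\varphi$ is
$$R^{-4}p^\circ_!\varphi=\ell^{\otimes k}.$$
By Step 2 and duality, a summand of $p_!\varphi$ indexed by a partition with $l$ parts has cohomology sheaves in degrees $\le-4l$. Also $R^{-4}p_!\varphi=\Delta_{k*}\ell_k$. Extension by zero from $\mathcal N^\circ$ to $\mathcal N$ therefore gives a map
$$\eta:\ell^{\otimes k}\to\ell_k.$$

*Step 4: $\eta\ne0$.* A commuting triple of matrices lies in $\mathcal N^\circ$ exactly when its stabiliser is the centraliser of a regular nilpotent matrix. So Lemma 5.2 preserves $\mathcal N^\circ\subset\mathcal N$. As $\eta$ is a map of local systems, we may replace $X$ by $\mathbb C^3$.

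Let $\mathcal Y$ be the stack of commuting nilpotent pairs $(A,B)$. It is irreducible of dimension $-1$ [Ba]. Let $\mathcal Y^\circ$ be the open part where $A$ is regular. By dimensional reduction,
$$H_c^{-2}(\pi^{-1}\mathcal Y^\circ,\varphi)\to H_c^{-2}(\pi^{-1}\mathcal Y,\varphi)$$
is an isomorphism of one-dimensional spaces.

Now $\pi^{-1}\mathcal Y=p^{-1}(S^k\mathbb A^1)$, where $\mathbb A^1$ is the third coordinate axis. A partition with $l$ parts contributes to the compactly supported cohomology over $S^k\mathbb A^1$, or over its diagonal, only in degrees $\le 2l-4l=-2l$. So restriction
$$H_c^{-2}(\pi^{-1}\mathcal Y,\varphi)\to H_c^{-2}(\mathcal N|_{\mathbb A^1},\varphi)=H_c^2(\mathbb A^1,\ell_k)$$
is also an isomorphism.

If $A$ is regular nilpotent, then $B$ and $C$ are polynomials in $A$. Hence $\pi^{-1}\mathcal Y^\circ$ is open in $\mathcal N^\circ|_{\mathbb A^1}$. The composite of the two isomorphisms therefore factors through $H^2_c(\mathbb A^1,\eta)$. So $\eta\neq0$, and $\ell_k\cong\ell^{\otimes k}$. ∎

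## 6. Proof of Theorem A and Corollary B

For a separated algebraic space $B$ of finite type, let $K^\oplus(B)$ be the group completion of the monoid of isomorphism classes in $\mathsf D^+(B)$ under direct sum. We impose no relations from nonsplit triangles.

**Lemma 6.1.** *If $[A]=[A']$ in $K^\oplus(B)$, then $\tau_{\le m}A\cong\tau_{\le m}A'$ for all $m$. If both objects are bounded, then $A\cong A'$.*

*Proof.* For bounded $K$, the map $\operatorname{End}K\to\prod_i\operatorname{End}({}^pH^iK)$ has nilpotent kernel and finite-dimensional target. So $\operatorname{End}K$ is semiprimary. Idempotents split in $\mathsf D^b(B)$, so this is a Krull–Schmidt category.

By hypothesis, $A\oplus C\cong A'\oplus C$ for some $C\in\mathsf D^+(B)$. Apply $\tau_{\le m}$ and cancel the bounded object $\tau_{\le m}C$. ∎

**Proof of Theorem A.** Convolution makes $\prod_{k\ge0}K^\oplus(S^kX)q^k$ a commutative ring. It acts on Laurent series whose $q^n$ coefficient lies in $K^\oplus(B_n)$.

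Let $\mathsf H(q)$, $\mathsf F^r(q)$, $\mathsf I(q)$ and $\mathsf P(q)$ be the generating series of the classes of $\mathsf H_k$, $\mathsf F^r_k$, $b_*\varphi_{\mathcal I_n}$ and $b_*\varphi_{\mathcal P_n}$. The last two are Laurent series by Lemma 4.1. Equation (5) gives
$$\mathsf I(q)\,\mathsf H(\mathbb L^{r/2}q)=\mathsf P(q)\,\mathsf H(\mathbb L^{-r/2}q).$$

In Proposition 5.1, separate the generators with $j\le rk-2$ from those with $j\ge rk-1$. The first set gives (2). The second is the original set of generators with $q$ replaced by $\mathbb L^rq$. Thus $\mathsf H(q)=\mathsf F^r(\mathbb L^{r/2}q)\,\mathsf H(\mathbb L^rq)$, or equivalently
$$\mathsf H(\mathbb L^{-r/2}q)=\mathsf F^r(q)\,\mathsf H(\mathbb L^{r/2}q).$$
The series $\mathsf H(\mathbb L^{r/2}q)$ has constant term $1$, so it is invertible. Therefore
$$\mathsf I(q)=\mathsf P(q)\,\mathsf F^r(q).\tag{6}$$
Each coefficient on each side of (6) is the class of an actual complex. Lemma 6.1 gives (i).

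For (ii), first note that objects of $\mathcal I_n$ and $\mathcal P_n$ are simple in the stable case. For $E\in\mathcal P_n$, this holds because an endomorphism vanishing on $\mathcal H^0(E)$ factors through a map $\mathcal H^1(E)[-1]\to E$, which is zero. So both stacks are $\mathbb G_m$-gerbes over algebraic spaces, as stated in §1.2.

For a fixed $x\in X$, the line bundle $\det(E|_x)$ on these stacks has weight $r\neq0$. Lemma 3.2(a) gives
$$b_*\varphi_{\mathcal I_n}\cong b_*\varphi_{I_n}\otimes\mathbb L^{1/2}\mathbb Q[t],$$
and likewise for $\mathcal P_n$. The class of $\mathbb L^{1/2}\mathbb Q[t]$ is a unit in $K^\oplus(\mathrm{pt})$, because $\mathbb Q[t]\cong\mathbb Q\oplus\mathbb L\,\mathbb Q[t]$. Cancel it from (6). The remaining complexes are bounded, so Lemma 6.1 gives (ii). ∎

**Proof of Corollary B.** For $v=(1,0,\beta)$ we have $I_n=I_n(X,\beta)$ and $P_n=P_n(X,\beta)$ [To1, Proposition 3.12]. Apply Theorem A(ii) over a point.

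When $\beta=0$, the space $P_0$ is a point and the other $P_n$ are empty. Hence $H^*(\operatorname{Hilb}^kX,\varphi)\cong H^*(S^kX,\mathsf F^1_k)$. Substituting this into Theorem A(ii) gives the first formula. Taking cohomology in (2) gives the second. ∎

## 7. Proof of Theorem D

We use two further results.

- A finite type stack with affine diagonal and reductive stabilisers at closed points has an affine Nisnevich cover by a stack $[V/GL_m]$ with $V$ affine [AHHR, §1].
- For an oriented $(-1)$-shifted symplectic stack with such a cover, $\mathrm{gr}_!\,\mathrm{ev}^*\nu^{\rm mot}=\mathbb L^{e/2}\nu^{\rm mot}_{\operatorname{Grad}}$ [Bu, Theorem 4.2.2].

Let $E$ be a closed point of $\mathcal M_n$ in the stable case. It is isomorphic to the associated graded of each of its filtrations in $\mathcal M_n$. So $E\cong F\oplus Q[-1]$, with $F$ a stable sheaf and $Q$ a direct sum of skyscraper sheaves $\mathcal O_x$.

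We have $d'(F)=0$. Otherwise the triangle of Lemma 4.2(b) would degenerate $E$ to an object with larger $d$. So there are no nonzero maps in either direction between $F$ and $Q[-1]$. Hence $\operatorname{Aut}E=\mathbb G_m\times\prod GL_{k_i}$ is reductive, and Bu's identity applies to $\mathcal M_n$.

Restrict that identity to the centres in Lemma 4.2, which are open in $\operatorname{Grad}\mathcal M_n$. On each centre, $\nu^{\rm mot}$ is a box product, by (F3) and the motivic Thom–Sebastiani theorem (see [Ch, §3.3]). Put $h(q)=\sum_kq^k\int_{\mathcal C_k}\nu^{\rm mot}$. Computing $\int_{\mathcal M_n}\nu^{\rm mot}$ with the two stratifications gives
$$h(\mathbb L^{-r/2}q)\sum_n\mathrm{DT}^{\rm mot}_{n,v}\,q^n=h(\mathbb L^{r/2}q)\sum_n\mathrm{PT}^{\rm mot}_{n,v}\,q^n.$$
For $v=(1,0,0)$ the PT series is $1$, so $Z_0(q)=h(\mathbb L^{1/2}q)/h(\mathbb L^{-1/2}q)$. The product in Theorem D therefore telescopes to $h(\mathbb L^{r/2}q)/h(\mathbb L^{-r/2}q)$. ∎
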